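\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

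\begin{document}

\title[Gluing Landau-Ginzburg Models]{Gluing Landau-Ginzburg Models: Tyurin Degenerations and Projective Calabi-Yau Mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doran, Harder, and Thompson conjectured that the mirror of a Calabi-Yau manifold with a Tyurin degeneration is obtained by gluing the Landau-Ginzburg models of the two components. Their gluing produces only a smooth manifold. We prove, in every dimension at least three, that families of Landau-Ginzburg models with suitable large volume asymptotics glue to projective Calabi-Yau manifolds. We then construct such families for blow-ups of the four Fano threefolds with $b_2=1$ and $b_3=0$. This gives an unconditional construction of mirror threefolds which uses no toric geometry. It exchanges Hodge numbers, reproduces the cup product, and applies to threefolds of Picard number one.
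\end{abstract}

\maketitle

\section{Introduction}

This paper has two goals. The first is to carry out the gluing of Landau-Ginzburg models proposed by Doran, Harder, and Thompson within projective geometry. The second is to use this gluing to construct mirrors of Calabi-Yau threefolds.

A \emph{Tyurin degeneration} is a semistable degeneration of a Calabi-Yau manifold $V$ to a union $X_1\cup_Z X_2$ of two quasi-Fano manifolds, meeting along a common anticanonical divisor. The conjecture of \cite{DHT} is that the Landau-Ginzburg models $Y_i$ of the pairs $(X_i,Z)$ glue to a Calabi-Yau manifold $W$, fibred over $\bP^1$, which is mirror to $V$. In \cite[Section 2]{DHT} this gluing is performed in the $C^\infty$ category. The result has the correct Euler number and, in dimension three, the correct Hodge numbers \emph{if} it is Calabi-Yau. The difficulty is to find the complex structure.

Most evidence for the conjecture starts from a mirror that is already known and then decomposes it. For K3 surfaces, Giovenzana and Thompson \cite{GT} gave a precise formulation, which Doran, Jones, Pichon-Pharabod, and Thompson \cite{DJPT} verified for three polarizing lattices. In higher dimensions there are results for toric complete intersections \cite{DHT,DKY}, for toric degenerations \cite{BD}, and for threefolds fibred by K3 surfaces of Picard rank $19$ \cite{DHT,DHNT,DPS}. Auroux \cite{Aur} studied double covers, Kanazawa \cite{Kan} carried out the gluing for elliptic curves, and Lee \cite{Lee2} built mirror pairs by smoothing normal crossing varieties on both sides. Our first result produces $W$ directly from $Y_1$ and $Y_2$.

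\begin{theorem}\textup{(Theorem \ref{thm:glue})}
Let $X_1\cup_ZX_2$ be the central fibre of a Tyurin degeneration of Calabi-Yau $n$-folds, with $n\geq3$. Suppose that the two components have Landau-Ginzburg models, in the sense of Definition \ref{def:LG}, near ample classes that agree on $Z$. Then, after a small deformation, these models glue to a projective Calabi-Yau $n$-fold fibred over $\bP^1$. It is diffeomorphic to the manifold of Doran, Harder, and Thompson.
\end{theorem}

We make no assumption on the types of the singular fibres. Our Landau-Ginzburg models are families over the complexified K\"ahler moduli of $X_i$, whose outer fibres approach the large complex structure limit of the mirror of $Z$. If $H^2(X_1;\bQ)$ and $H^2(X_2;\bQ)$ have different images in $H^2(Z;\bQ)$, we also require one extra parameter for each missing class. The proof lets the parameters vary holomorphically over the base of the fibration, and uses Hodge modules to show that this creates no singularities.

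Our second result needs no hypothesis on the existence of Landau-Ginzburg models. Call $\bP^3$, the quadric $Q$, the quintic del Pezzo threefold $V_5$, and the prime Fano threefolds $V_{22}$ the \emph{minimal Fano threefolds}. Write $H$ for the hyperbolic plane lattice.

\begin{theorem}\textup{(Theorem \ref{thm:mirror})}\label{thm:intro2}
Let $X_1',X_2'$ be minimal Fano threefolds containing the same smooth anticanonical K3 surface $Z$, and set $N_i'=-K_{X_i'}|_Z$. Let $C_1,\dots,C_m\subset Z$ be smooth curves of genus at least $2$ such that
\begin{equation}\label{eq:balance}
\textstyle\sum C_j=N_1'+N_2',\qquad \sum x_jC_j=N_2'\quad\text{for some real }0<x_1<\dots<x_m<1.
\end{equation}
Let $L\subset H^2(Z;\bZ)$ be the saturation of their span. Assume that $L^\perp$ contains a copy of $H$, and that no $C_j$ lies in a copy of $H$ inside $L$.

Fix $0\leq q\leq m$, and blow up $C_1,\dots,C_q$ in $X_1'$ and $C_m,\dots,C_{q+1}$ in $X_2'$, in these orders. The union of the blow-ups smooths to a Calabi-Yau threefold $V$, and their Landau-Ginzburg models glue to a family of K3 fibred projective Calabi-Yau threefolds $W$ with
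\[h^{1,1}(W)=h^{2,1}(V),\qquad h^{2,1}(W)=h^{1,1}(V).\]
The cup product on $H^2(V;\bR)$ gives the leading term of $\int_W\Omega\wedge\overline\Omega$.
\end{theorem}

The second condition in \eqref{eq:balance} ensures that the union is projective. When $L$ has rank one, mirrors of this kind are known from \cite{DHT,DHNT}. Lattices of higher rank give, for instance, mirrors for threefolds of Picard number one and degrees $17$, $18$, $19$, and $20$ (Example \ref{ex:main}).

Two parts of the general picture remain open. We do not construct Landau-Ginzburg models for arbitrary quasi-Fano manifolds, and we do not compare the periods of $W$ with the Gromov-Witten invariants of $V$.

\subsection{Structure of the paper}

Section \ref{sec:glue} defines Landau-Ginzburg models and proves the gluing theorem; its main ingredient is Lemma \ref{lem:slope}. Section \ref{sec:K3} builds K3 fibrations from period maps. The main result there is Proposition \ref{prop:kulikov}, which produces projective Kulikov models in families. Section \ref{sec:threefolds} constructs Landau-Ginzburg models of blow-ups (Proposition \ref{prop:exist}), proves Theorem \ref{thm:intro2}, and concludes with examples.

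\section{Gluing Landau-Ginzburg models}\label{sec:glue}

A \emph{Calabi-Yau manifold} is a projective manifold with trivial canonical bundle and $H^j(\calO)=0$ for $0<j<\dim$. A \emph{quasi-Fano manifold} is a projective manifold with a smooth Calabi-Yau anticanonical divisor and $H^j(\calO)=0$ for $j>0$.

Let $X_0=X_1\cup_ZX_2$ be the central fibre of a Tyurin degeneration with general fibre $V$ of dimension $n\geq3$. Let $\rho_i\colon H^2(X_i)\to H^2(Z)$ be restriction and put $N_i=\rho_i(-K_{X_i})$, so that $N_1+N_2=0$. Let $L$ be the saturation of the sum of the images of the $\rho_i$ in $H^2(Z;\bZ)$, modulo torsion. Note that $H^2(X_0;\bC)=\{(t_1,t_2):\rho_1t_1=\rho_2t_2\}$.

\subsection{Landau-Ginzburg models at large volume}

The mirror family of $Z$ is parametrized by complexified K\"ahler classes of $Z$. We therefore fix a convex open set $\calT\subset L_\bC$, invariant under translation by $L_\bR$, and a smooth family $\calS\to\calT/L$ of Calabi-Yau $(n-1)$-folds. We also fix a relatively ample line bundle $\calA$ and a nowhere vanishing relative holomorphic $(n-1)$-form $\sigma$ on $\calS$.

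Put $\Delta=\{|w|<2\}$ and $A=\{\frac12<|w|<2\}$. Let $X$ be one of the $X_i$, and drop the index. Choose a complement $L'$ to $\rho(H^2(X;\bC))$ in $L_\bC$, with a norm.

\begin{definition}\label{def:LG}
Let $U\subset H^2(X;\bR)$ be an open convex cone of ample classes. A \emph{Landau-Ginzburg model of $(X,Z)$ over $U$} is a complex manifold $\calY$ with a projective morphism $(\pi,w)\colon\calY\to B\times\Delta$, where
\[B=\{(t,v)\in H^2(X;\bC)\times L' : \Imm t\in\omega+U,\ |v|<1\}\]
for some $\omega\in U$, such that the following hold.
\begin{enumerate}
\item The map $\pi$ is a submersion and has a nowhere vanishing relative holomorphic $n$-form $\Omega$.
\item Over $B\times A$, the family is the pull-back of $\calS$ by
\[\tau(t,v,w)=\rho(t)+\tfrac{i}{2\pi}N\log w+vw+\eta(t,v,w).\]
Here $\eta$ is holomorphic, and it tends to zero uniformly on $\{\Imm t\in y\omega+U\}$ as $y\to\infty$.
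\item Some positive power of $\calA$ extends to a relatively ample line bundle on $\calY$. Over $B\times A$ we have $\Omega=g\,\sigma\wedge\frac{dw}{2\pi iw}$, where $g$ has winding number zero around $A$.
\end{enumerate}
We write $Y_t=\pi^{-1}(t,0)\cap\{|w|\leq1\}$, and $F$ for a smooth fibre of $w$ on $Y_t$.
\end{definition}

\begin{remark}
In the coordinates $q^\beta=e^{2\pi i\,t\cdot\beta}$, condition (2) says that the fibre over $w$ has moduli $q^\beta w^{-N\cdot\beta}$ to leading order. This is the usual behaviour of the mirror of a toric Fano manifold. The parameter $v$ is absent when $\rho_1$ and $\rho_2$ have the same rational image.
\end{remark}

The following numerical conditions are modelled on those of \cite[Section 2]{DHT}. They are not needed for the gluing itself.

\begin{definition}\label{def:top}
The model is \emph{topologically mirror} to $(X,Z)$ if the Euler numbers satisfy $e(F)=(-1)^{n-1}e(Z)$ and $e(Y_t,F)=(-1)^ne(X)$. When $n=3$ we also require that $\calS$ is the family of Section \ref{sec:family}, that $b_2(Y_t,F)=h^{2,1}(X)$, and that the image of $H^2(Y_t;\bQ)$ in $H^2(F;\bQ)$ is the orthogonal complement of $H\oplus\rho(H^2(X))$.
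\end{definition}

\subsection{Varying the parameters over the disc}

At large volume, the singular fibres of $Y_t$ can be exponentially close to each other. We need an estimate which is insensitive to this. At a critical point of $(\pi,w)$ there is a unique covector $p$ on $B$ with $dw=p\circ d\pi$, since $\pi$ is a submersion.

\begin{lemma}\label{lem:slope}
There is a constant $K$ such that $|p|\leq K/c$ at every critical point whose image in $B$ has distance at least $c$ from the boundary.
\end{lemma}

\begin{proof}
Write $f=(\pi,w)$ and $S=B\times\Delta$. Let $\widetilde\Xi\subset\calY\times_ST^*S$ be the set of pairs $(y,\xi)$ with $\xi\circ df_y=0$, and let $\Xi$ be its image in $T^*S$. We first show that $\Xi$ is Lagrangian, by an argument in the style of Popa and Schnell \cite{PS}.

By Saito's strictness theorem \cite[Th\'eor\`eme 5.3.1]{Sai}, the associated graded of the filtered $\mathcal D$-module $\mathcal H^0f_+\omega_\calY$ is $R^0f_*K^\bullet$. Here
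\[K^\bullet=\omega_\calY\otimes\textstyle\bigwedge^{-\bullet}T_\calY\otimes f^*\Sym T_S\]
is the Koszul complex of the equations of $\widetilde\Xi$. So the characteristic variety lies in $\Xi$. Conversely, $\omega_\calY$ has a nowhere vanishing global section. The maps $K^0\to K^\bullet\to\mathcal H^0(K^\bullet)$ send it to a section of $R^0f_*K^\bullet$, and then to a generator of $\omega_\calY\otimes\calO_{\widetilde\Xi}$. The support of this section is therefore all of $\Xi$. Hence $\Xi$ is the characteristic variety of a holonomic module, so it is a union of conormal varieties.

Every nonzero covector in $\Xi$ has a nonzero $dw$-component. Thus, apart from the zero section, $\Xi$ consists of conormal varieties of hypersurfaces. Their union is the discriminant of $f$. It lies in $\{|w|\leq\frac12\}$, so it is a finite branched cover of $B$, with local branches $w=c_1(b),\dots,c_M(b)$. Every value of $p$ is a limit of values of the $dc_j$, so it suffices to bound these.

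The critical locus is proper over $B$, so the $dc_j$ are locally bounded. Hence $\sum|dc_j|^2$ extends across the branch locus as a plurisubharmonic function. Off the branch locus it is one quarter of the Laplacian of $\sum|c_j|^2$, which is plurisubharmonic on $B$ and bounded by $M$. Integrating against a cut-off function bounds the mean of $\sum|dc_j|^2$ over a ball of radius $c/2$ by a constant times $M/c^2$. The mean value inequality completes the proof.
\end{proof}

For a holomorphic map $\beta\colon\Delta\to B$, set $Y_\beta=\{y\in\calY:\pi(y)=\beta(w(y))\}$.

\begin{proposition}\label{prop:vary}
Given $c>0$, there is $c'>0$ with the following property. Let $b=(t,0)$ have distance at least $c$ from the boundary of $B$, and suppose that $\sup_\Delta|\beta-b|<c'$. Then $Y_\beta$ is smooth, and $Y_\beta\cap\{|w|\leq1\}$ is isotopic to $Y_t$. Moreover $Y_\beta$ has a nowhere vanishing holomorphic $n$-form, which equals $g(\beta(w),w)\,\sigma\wedge\frac{dw}{2\pi iw}$ over $A$.
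\end{proposition}

\begin{proof}
The differential of $\pi-\beta\circ w$ is surjective wherever $(\pi,w)$ is a submersion. At a critical point it equals $(1-\beta'(w)\otimes p)\circ d\pi$. There $|w|\leq\frac12$, so Cauchy's estimate and Lemma \ref{lem:slope} give $|\beta'||p|<1$ for small $c'$. Hence $Y_\beta$ is smooth. The same holds for $b+s(\beta-b)$ with $0\leq s\leq1$, which gives the isotopy. Finally, $\Omega/dw$ generates the relative dualizing sheaf of $(\pi,w)$, and this sheaf commutes with base change.
\end{proof}

\subsection{The gluing theorem}

Suppose that each $(X_i,Z)$ has a Landau-Ginzburg model over a cone $U_i$, with the same family $\calS$. Let $\rho_1t_1=\rho_2t_2$. The boundaries of $Y_{1,t_1}$ and $Y_{2,t_2}$ are the pull-backs of $\calS$ by the loops $\tau_1(t_1,0,w)$ and $\tau_2(t_2,0,1/w)$, for $|w|=1$. Since $N_2=-N_1$, a straight-line homotopy in $\calT$ joins these loops. Parallel transport along it identifies the two boundaries. The resulting closed manifold $W^{\mathrm{top}}_t$ is the gluing of \cite[Section 2.2]{DHT}.

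\begin{theorem}\label{thm:glue}
Suppose that $U=(U_1\times U_2)\cap H^2(X_0;\bR)$ is nonempty. Then for some $\omega\in U$ there is a holomorphic family of Calabi-Yau $n$-folds $W_t\to\bP^1$, parametrized by the $t\in H^2(X_0;\bC)$ with $\Imm t\in\omega+U$, such that the following hold.
\begin{enumerate}
\item $W_t$ is the union of $Y_{1,\beta_1}$ and $Y_{2,\beta_2}$, where $\beta_i-(t_i,0)$ tends to zero uniformly at large volume.
\item $W_t$ is diffeomorphic to $W_t^{\mathrm{top}}$.
\item If both models are topologically mirror, then $e(W_t)=(-1)^ne(V)$. If moreover $n=3$, then $h^{1,1}(W_t)=h^{2,1}(V)$ and $h^{2,1}(W_t)=h^{1,1}(V)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We solve a nonlinear Cousin problem, as in the gluing of sprays in Oka theory \cite{For}. Write $\beta_i=(t_i+s_i,v_i)$, where $s_i$ and $v_i$ are bounded holomorphic functions on $\Delta$. We want
\begin{equation}\label{eq:match}
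\tau_1(\beta_1(w),w)=\tau_2(\beta_2(1/w),1/w)\qquad(w\in A).
\end{equation}
The terms in $t_i$ and $\log w$ cancel, leaving
\[\rho_1s_1(w)+wv_1(w)-\rho_2s_2(1/w)-w^{-1}v_2(1/w)=\eta_2(\beta_2(1/w),1/w)-\eta_1(\beta_1(w),w).\]
The left side is a linear operator to the Banach space of bounded holomorphic maps $A\to L_\bC$. It is independent of $t$, and Laurent decomposition gives it a bounded right inverse $\Theta$. Indeed, $(s_1,v_1)$ produces all positive powers of $w$ and $(s_2,v_2)$ produces all negative powers. The constants are produced because the images of $\rho_1$ and $\rho_2$ span $L_\bC$.

Substitute $(s_1,v_1,s_2,v_2)=\Theta\varphi$. The equation becomes $\varphi=E_t(\varphi)$, where $E_t$ is holomorphic on a fixed ball and tends to zero uniformly at large volume. By Cauchy's estimate, $E_t$ is a contraction on the ball of half the radius once $\omega$ is large. Its fixed point is holomorphic in $t$ and tends to zero.

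By Proposition \ref{prop:vary}, the $Y_{i,\beta_i}$ are smooth. By \eqref{eq:match} they agree over $A$, so they glue to a compact complex manifold $W_t\to\bP^1$. The isotopies of that proposition give (2). Suitable powers of the two relatively ample bundles agree over $A$, so $W_t$ is projective.

The ratio of the two volume forms is a function on $A$ with winding number zero. It is therefore a product of units on the two discs, so $K_{W_t}$ is trivial. By Koll\'ar's theorem \cite{Kol}, the sheaves $R^jw_*\calO$ are torsion free. Hence they vanish for $0<j<n-1$, while $w_*\calO=\calO_{\bP^1}$ and $R^{n-1}w_*\calO\cong\omega_{\bP^1}$. The Leray spectral sequence now shows that $W_t$ is Calabi-Yau.

Part (3) is the computation of \cite[Section 2]{DHT}, which we recall. The first claim follows from $e(W_t)=e(Y_{1,t_1})+e(Y_{2,t_2})$ and $e(V)=e(X_1)+e(X_2)-2e(Z)$. Now let $n=3$ and $k=\operatorname{rank}L$. Each $Y_{i,t_i}$ has $b_1=0$. The common boundary has $b_1=1$, and its $H^2$ injects into $H^2(F)$. The images of the two groups $H^2(Y_{i,t_i};\bQ)$ meet in $(H\oplus L)^\perp$, which has rank $20-k$. The Mayer-Vietoris sequence gives
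\[b_2(W_t)=1+h^{2,1}(X_1)+h^{2,1}(X_2)+(20-k).\]
This equals $h^{2,1}(V)$ by Lee's formulae \cite{Lee1}, \cite[Theorem 2.4]{DHT}. The remaining equality follows from the Euler numbers.
\end{proof}

\section{K3 fibrations from period maps}\label{sec:K3}

In this section $Z$ is a K3 surface. We describe its mirror family, then extend pull-backs of that family across logarithmic singularities of the period map.

\subsection{The mirror family}\label{sec:family}

Let $L$ be a primitive sublattice of $\Lambda=H^2(Z;\bZ)$ which lies in $\Pic(Z)$ and contains an ample class. Suppose that $L^\perp=H\oplus\check L$, so that $\check L$ is the mirror lattice of \cite{Dol}. Write elements of $T:=\check L^\perp=H\oplus L$ as $(a,l,b)$, with square $l^2-2ab$. Put
\[\epsilon=(0,0,1),\qquad e^\tau=(1,\tau,\tau^2/2)\quad(\tau\in L_\bC).\]
Translation of $\tau$ by an element of $L$ is induced by an isometry of $\Lambda$ fixing $\check L$ and $\epsilon$. A \emph{root} is a lattice vector of square $-2$.

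Choose $h\in\check L$ with $h^2>0$ which is orthogonal to no nonzero vector of the dual lattice $\check L^\vee$ of square at least $-2$. This excludes only a locally finite set of hyperplanes. A root of $\Lambda$ which is orthogonal to $h$ and to a period point in $T_\bC$ must then lie in $T$. By the Torelli theorem, away from the hyperplanes of the roots of $T$, the period domain of $T$ carries an equivariant family of smooth K3 surfaces on which $h$ is ample. Across a general point of such a hyperplane, the quotient by the reflection carries a family acquiring one node \cite[Section 2]{AE}, \cite{AE2}.

Let $\calK\subset L_\bR$ be the open Weyl chamber containing the ample classes, and set
\[\calT=\{\tau:\Imm\tau\in\calK,\ (\Imm\tau)^2>2\}.\]
No root $(a,l,b)$ is orthogonal to $e^\tau$ for $\tau\in\calT$. For $a=0$ this holds because $\Imm\tau\cdot l\neq0$. For $a\neq0$, orthogonality reads $(\tau-l/a)^2=-2/a^2$, which forces $(\Imm\tau)^2\leq2$. We obtain a smooth family $\calS\to\calT/L$. We take $\calA$ to represent a multiple of $h$, and $\sigma$ to have class $e^\tau$.

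\subsection{Projective Kulikov models}

Let $P$ be a convex domain in a complex vector space. Let $f(p,z)$ be a holomorphic $L_\bC$-valued function near $P\times\{0\}$, and let $C\in L$ have $C^2>0$. We consider
\[\tau=f(p,z)+\tfrac{1}{2\pi i}C\log z.\]

\begin{proposition}\label{prop:kulikov}
Suppose that $\tau\in\calT$ for $z\neq0$, that $\Imm f(p,0)\cdot\delta\neq0$ for all $p$ and all roots $\delta\in L\cap C^\perp$, and that $C$ lies in no copy of $H$ inside $L$. Then $\tau^*\calS$ extends across $z=0$ to a projective family whose total space is smooth over $P$. A power of $\calA$ extends to a relatively ample bundle, and $\sigma\wedge dz$ extends to a nowhere vanishing relative form. The fibres over $z=0$ are Type III surfaces with $C^2/2+2$ components and Euler number $24+C^2$.
\end{proposition}

Kulikov models need not be projective (see \cite{HL}), so the main issue is projectivity. We call the restriction to a fixed $p$ a \emph{slice}. We use the following results of Friedman and Scattone \cite{FS}, in the form given in \cite[Sections 3 and 4]{AE}, and of Shepherd-Barron. Components of a Kulikov surface may have self-intersections.

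\begin{enumerate}[(K1)]
\item Each slice has a Kulikov model, without base change; see also \cite[Theorem 35]{HT}. Its dual complex is a triangulation of the sphere with $C^2$ triangles, and $\sigma$ generates its relative dualizing sheaf. This gives the stated numerical invariants.
\item Consider collections of divisor classes on the normalized components whose degrees agree along the double curves. These \emph{numerically Cartier} classes, modulo the classes of vertical divisors, form a lattice isometric to $\Lambda_0:=C^\perp\subset\epsilon^\perp/\epsilon$.
\item The smoothing component of the deformation space of the central fibre is smooth. Its singular members are locally trivial deformations, parametrized by a smooth divisor $u=0$. Its period map is $f_0+\frac1{2\pi i}C\log u$, where $(f_0\bmod C,\,u)$ are local coordinates. So a Kulikov model of one slice extends to the nearby slices.
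\item An effective divisor which is flat over the disc and nef on the smooth fibres becomes nef after finitely many flops to other Kulikov models \cite[proof of Theorem 1]{SB}.
\end{enumerate}

Call an irreducible curve in the central fibre \emph{negative} if all its lifts to normalized components have negative square. By adjunction and the triple point formula, it is a smooth rational curve of one of three types: (M0) a $(-2)$-curve disjoint from the double locus, (M1) a $(-1)$-curve meeting the double locus once, or (M2) a double curve with self-intersections $(-1,-1)$.

\begin{lemma}\label{lem:nonull}
Under the hypotheses of Proposition \ref{prop:kulikov}, no negative curve $R$ has degree zero both on an extension of a power of $\calA$ and on all vertical divisors.
\end{lemma}

\begin{proof}
Suppose that $R$ is such a curve. By (K2) it defines $\bar r\in\Lambda_0^\vee$ with $\bar r\cdot h=0$. Over $\bQ$, the lattice $\Lambda_0$ is the sum of $\check L$ and the negative definite lattice $L\cap C^\perp$. By the choice of $h$,
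\begin{equation}\label{eq:inL}
\bar r^2\geq-2\quad\Longrightarrow\quad\bar r\in L_\bQ\cap C^\perp\text{ and }\bar r^2\leq0.
\end{equation}

If $R$ has type (M0), it is numerically Cartier, so $\bar r$ is a root in $L\cap C^\perp$. The sphere $R$ moves to nearby fibres, where its period is $f\cdot\bar r$ plus an integer. This period tends to zero with $z$, contrary to the hypothesis on $f$.

Otherwise, regard $R$ as a $(-1)$-curve on one normalized component. Each oriented edge of the dual complex gives a class, namely the difference of the two lifts of the double curve. Extend this linearly to a map $x\mapsto\xi(x)$ on real $1$-cochains. The numerically Cartier classes are those orthogonal to every $\xi(x)$, and the vertical classes are the $\xi(x)$ with $x$ a coboundary. The triple point formula gives $\xi(x)^2=-|dx|^2$, where the norm is the sum of squares over triangles.

It follows that $x\mapsto R\cdot\xi(x)$ is an integral $1$-cycle. It is the boundary of an integral $2$-chain with coefficients $b_1,\dots,b_{C^2}$. Since $R$ has degree one on the boundary cycle of its component, the coefficients of the $1$-cycle have odd sum. So $\sum b_j$ is odd.

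Subtract the mean from $(b_j)$ to obtain $\bar b$, and choose $x$ with $dx=\bar b$. Then $R+\xi(x)$ is numerically Cartier and represents $\bar r$, so $\bar r^2=-1+|\bar b|^2$. Now
\[C^2|\bar b|^2=C^2\sum b_j^2-\Big(\sum b_j\Big)^2=\sum_{j<k}(b_j-b_k)^2.\]
This integer is odd, because $C^2$ is even. It is at least $C^2-1$, because the $b_j$ are not all equal. It is at most $C^2$ by \eqref{eq:inL}. Hence $\bar r^2=-1/C^2$.

As $\epsilon^\perp/\epsilon$ is unimodular, it contains a vector $l$ whose projection to $C^\perp$ is $\bar r$. By \eqref{eq:inL} we have $l\in L$. The Gram determinant of $C$ and $l$ is $-1$, so they span a copy of $H$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kulikov}]
We use the minimal model program \cite{BCHM} for projective morphisms of analytic spaces \cite{Fuj}.

\emph{One slice.} Let $X$ be a Kulikov model of the slice. Modify its central fibre to obtain a smooth projective model $\widetilde X\to X$, with an ample $\bQ$-divisor $D$ extending a multiple of $\calA$. Scale $D$ to be small, then perturb it generically by vertical divisors. The ample model $\overline X$ of $K_{\widetilde X}+D$ is isomorphic to $X$ in codimension one. By finiteness of ample models, $\overline X$ is unchanged by further small vertical perturbations, so all vertical divisors on it are $\bQ$-Cartier.

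Apply (K4) to the strict transform of a very ample divisor on $\overline X$. By the negativity lemma, we obtain a Kulikov model with a small morphism to $\overline X$. Any contracted curve would be negative and would contradict Lemma \ref{lem:nonull}. So $\overline X$ is itself a Kulikov model. By (K3) it extends to the nearby slices, and its ample bundle extends because $h$ remains of type $(1,1)$. By the Torelli theorem, the result agrees with $\tau^*\calS$ for $z\neq0$. Call such a projective extension a \emph{local filling}.

\emph{All slices.} Two local fillings are minimal models of the same family, so they are isomorphic in codimension one where both are defined. Since $P$ is simply connected, an ample extension $\mathcal B$ of a power of $\calA$ on one local filling determines, by strict transform, a line bundle on all of them. Let $P'\subset P$ be the nonempty open set of points near which some local filling has $\mathcal B$ ample. Over $P'$ these fillings glue, by uniqueness of ample models. It remains to show that $P'$ is closed.

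Take a local filling at a point $p$ in the closure of $P'$. Every vertical divisor dominates a neighbourhood of $p$, so $\mathcal B$ has no fixed components. Run the $\mathcal B$-minimal model program over $(p,0)$. Each contraction is small. It is also small on the slice over $p$: a component $S$ is contracted by a semiample class $D$ exactly when $D^2\cdot S=0$, and this number is constant in the family. So each step flops negative curves on the slice. Such flops deform \cite[Theorem 11.10]{KM}, so each step gives another local filling.

The program ends with $\mathcal B$ semiample. Its contraction is an isomorphism over $P'$, since there it is a small morphism onto a manifold. As above, it is small on the slice over $p$. A contracted curve of type (M1) or (M2) has normal bundle $\calO(-1)^2$ in the slice. It would persist in all nearby slices, which is impossible. A contracted curve of type (M0) is excluded by Lemma \ref{lem:nonull}. Hence $\mathcal B$ is ample and $p\in P'$.
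\end{proof}

\section{Application to mirror symmetry for threefolds}\label{sec:threefolds}

We keep the notation of Section \ref{sec:family}. Let $X'$ be a minimal Fano threefold containing $Z$ as an anticanonical divisor. Write $N'=-K_{X'}|_Z=rD$, where $r$ is the index and $D^2=2\nu$, and assume that $D\in L$. For $\bP^3$, $Q$, $V_5$, $V_{22}$ we have
\[(\nu,r)=(2,4),\ (3,3),\ (5,2),\ (11,1).\]

\subsection{The minimal Fano threefolds}

We begin with the modular description of the mirror of $X'$, due to Golyshev \cite{Gol}. Put $T_0=H\oplus\bZ D$. Its period domain is the upper half plane $\bH$, via $z\mapsto e^{zD}$. The reflection in a root $(a,bD,c)$ with $a>0$ acts as the half-turn about $b/a+i/(a\sqrt\nu)$.

Take the roots with $a\leq1,1,2,3$ in the four cases, and consider the region above their semicircles $|z-b/a|=1/(a\sqrt\nu)$. All its vertices have the same height. In a strip of width $r$ there are four arcs, and the angles sum to $2\pi$. The exception is $\nu=3$, where there are three arcs, the angles sum to $\pi$, and one vertex is fixed by the root $(2,D,2)$.

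By Poincar\'e's polygon theorem, we obtain a group $G$ which is the free product of four groups of order two, generated by root reflections. Their product acts on $\bH$ as translation by $r$. It has determinant one on $T_0$, so it is the isometry which translates $\tau$ by $N'$. The quotient map $u\colon\bH\to\bH/G\cong\bC$ has four branch values $c_1,\dots,c_4$. We normalize $u$ so that near $u=\infty$
\[\tau_0(u):=zD=\tfrac{i}{2\pi}N'\log u+O(1/u).\]

To deform this period map in the directions of $L$, we must know that it meets no other root hyperplanes.

\begin{lemma}\label{lem:NL}
Every root of $T$ orthogonal to some $e^{zD}$ lies in $T_0$.
\end{lemma}

\begin{proof}
We claim that if $l\in\Pic(Z)\setminus\bZ D$, then its projection to $D^\perp$ has square at most $-2$. Granting this, a root outside $T_0$ projects to a vector of nonnegative square in $T_0\otimes\bQ$. If the root is orthogonal to $e^{zD}$, this projection vanishes. We would then have a root in $L\cap D^\perp$, contradicting ampleness.

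Suppose the claim fails. Changing $l$ by a sign and a multiple of $D$, we may assume that $d=l\cdot D$ lies in $[0,\nu]$. Then $d^2/2\nu-2<l^2<d^2/2\nu$. So $l^2\geq0$, $d>0$, and $h^0(l)\geq l^2/2+2$.

Let $\nu\leq5$. Either $l^2=0$ and $d\leq\min(\nu,4)$, or $(\nu,d,l^2)=(5,5,2)$. The moving part of $|l|$ gives a smooth curve in $X'$ of positive genus and degree at most $\min(\nu,4)$, or a curve in $V_5$ of degree $5$ and genus at least $2$. There is no such curve for $\nu=2$. For $\nu=3$ it is a plane cubic, whose plane would lie in $Q$.

For $\nu=5$ the curve lies in a $\bP^3$. Now $V_5$ is cut out by the five Pfaffians of a skew $5\times5$ matrix, and it contains no plane or quadric surface. So the curve is an elliptic quartic, and the Pfaffians restrict to a pencil on $\bP^3$. The Pfaffians give the kernel of a matrix of rank four, so this kernel is constant on a general quadric of the pencil. That quadric spans $\bP^3$, so all the matrices have a common kernel vector. The Pfaffians are then proportional, a contradiction.

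Let $\nu=11$. Then $l^2=0,2,4$, with $d\leq6,9,11$ respectively. Intersect $Z$ with a very general anticanonical surface, which has Picard group $\bZ D$. This gives a smooth curve of genus $12$, on which $l$ cuts out a $g^1_d$, $g^2_d$, or $g^3_d$. In each case the Brill-Noether number is negative, contradicting Lazarsfeld's theorem \cite{Laz}.
\end{proof}

The function
\[\varphi(z)=u'(z)\prod_j(u-c_j)^{-1/2}\,e^{zD}\]
is holomorphic, nowhere zero, and $G$-equivariant on $\bH$. After scaling, $\varphi=g_0(u)e^{\tau_0}/u$ near infinity, with $g_0(\infty)=1$.

There is also an equivariant holomorphic map $\kappa\colon\bH\to T_0\otimes\bC$ with $\kappa\cdot\varphi=1$ and $\kappa^2=0$. Indeed, $G$ has a torsion-free subgroup of index two, whose quotient is Stein. So we can solve $\kappa\cdot\varphi=1$ there and average. We then replace $\kappa$ by $\kappa-\frac12\kappa^2\varphi$.

Let $L_0=D^\perp\subset L_\bC$. For $\mu\in L_0$ the vector
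\[\varphi_\mu=\varphi+\mu-\tfrac12\mu^2\kappa\]
is isotropic and equivariant. Fix a large radius $R$. For small $\mu$, this is a period map over $|u|<4R$. Its pairing with each of the four roots is anti-invariant under the reflection, so it has a simple zero at the fixed point. By Lemma \ref{lem:NL} and compactness, the map meets root hyperplanes only over the $c_j$, and only one at each fixed point. It therefore defines a family of $h$-polarized K3 surfaces which is smooth except for one node over each $c_j$. The local equation at the node is $z_1z_2-z_3^2=u-c_j$, so the total space is smooth.

Let $s(u)\in\bC$ and $\mu(u)\in L_0$ be small holomorphic functions on $|u|<2R$, and pull this family back by $u\mapsto(\mu(u),ue^{s(u)})$. We call the result a \emph{core}. It has smooth total space and four nodal fibres. Over the annulus $R/2<|u|<2R$, its period has the form $g(u)e^{\tau}/u$.

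\begin{lemma}\label{lem:core}
For each sufficiently small holomorphic map $\alpha\colon\{|u|<2R\}\to L_\bC$, there is a core with
\[\tau=\tau_0+\alpha+\psi,\]
where $\psi$ is holomorphic on $\{|u|>R/2\}\cup\{\infty\}$. The functions $s$, $\mu$, and $\psi$ depend holomorphically on $\alpha$ and vanish for $\alpha=0$.
\end{lemma}

\begin{proof}
Work with bounded holomorphic functions, and require $\psi(\infty)\in L_0$. The derivative of $(s,\mu,\psi)\mapsto\tau-\tau_0-\psi$ at the origin is
\[(s,\mu,\psi)\longmapsto s\,u\frac{dz}{du}D+\frac{u\mu}{g_0}-\psi.\]
For large $R$, both $u\,dz/du$ and $g_0$ are units on $\{|u|\geq R/4\}\cup\{\infty\}$. Laurent decomposition, applied separately in $\bC D$ and $L_0$, shows that this derivative is an isomorphism. The inverse function theorem applies.
\end{proof}

\subsection{Blow-ups}

Let $C_1,\dots,C_m\subset Z$ be smooth curves of genus at least $2$. Assume that their classes lie in $L$, and that none lies in a copy of $H$ inside $L$. Let $X$ be the successive blow-up of $X'$ along these curves, and let $E_j$ be the total transforms of the exceptional divisors. The strict transform of $Z$ is isomorphic to $Z$, with normal class $N=N'-\sum C_j$.

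\begin{proposition}\label{prop:exist}
Let $\omega=-y_0K_{X'}-\sum y_jE_j$ be ample, with $y_0>y_1>\dots>y_m>0$. Then $(X,Z)$ has a Landau-Ginzburg model over a cone containing $\omega$, and this model is topologically mirror to $(X,Z)$.
\end{proposition}

\begin{proof}
Let $U$ be a small cone about $\omega$. Write $t=-t_0K_{X'}-\sum t_jE_j$, and from now on let $y_j=\Imm t_j$. Put
\[a_0=e^{2\pi it_0},\qquad a_j=-e^{2\pi it_j}\ \ (j\geq1),\qquad w=a_0u,\]
\[\alpha=vw-\tfrac{i}{2\pi}\sum_{j\geq1}C_j\log(1-w/a_j).\]
At large volume we have $|a_0|\ll|a_1|\ll\dots\ll|a_m|\ll1$, and $\alpha$ tends to zero on $|u|<2R$. Lemma \ref{lem:core} gives a core. Its period map $\tau=\tau_0+\alpha+\psi$ continues to the whole region $|u|>R/2$, $|w|<2$, with logarithmic singularities at the $a_j$ and monodromy in $L$.

We check that $\tau$ stays in $\calT$. Set $\xi=-\frac1{2\pi}\log|w|$ and
\[\Gamma(\xi)=(y_0-\xi)N'-\sum_j(y_j-\xi)_+C_j,\qquad\lambda_j=\tfrac1{2\pi}\log^+\tfrac{|a_j|}{|w-a_j|}.\]
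Then
\begin{equation}\label{eq:trop}
\Imm\tau=\Gamma(\xi)+\sum_j\lambda_jC_j+O(1),
\end{equation}
with an error bound independent of $R$ once the volume is large enough.

For $0\leq\xi\leq y_0$, convexity gives $(y_j-\xi)_+\leq(1-\xi/y_0)y_j$. The $C_j$ are nef, so
\[\Gamma(\xi)\in(y_0-\xi)\,\Gamma(0)/y_0+\overline\calK.\]
For $\xi<0$ we have $\Gamma(\xi)=\Gamma(0)+O(1)$. The class $\Gamma(0)/y_0=\rho(\Imm t)/y_0$ stays in a compact subset of $\calK$, and $y_0-\xi\geq\frac1{2\pi}\log(R/2)$. Choose $R$ large first, and then take the volume large. We find that $\Imm\tau\in\theta+\overline\calK$ for a fixed $\theta\in\calK$ with $\theta^2>2$. In particular $\tau\in\calT$.

For each root $\delta\in L$ we also get $|\Imm\tau\cdot\delta|\geq|\theta\cdot\delta|>0$. So Proposition \ref{prop:kulikov} applies at each $a_j$, with $P=B$. Gluing the core, the family $\tau^*\calS$, and these fillings gives $\calY\to B\times\Delta$. It is smooth over $B$, and a power of $\calA$ extends to a relatively ample bundle.

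On the annulus of the core, factor $g=g_+g_-$. Here $g_+$ is a unit on $|u|<2R$, and $g_-$ is a unit on $|u|>R/2$ with $g_-(\infty)=1$. Dividing the period of the core by $g_+$ gives a nowhere vanishing relative form $\Omega$, equal to $g_-\,\sigma\wedge\frac{dw}{2\pi iw}$ outside the core. On $A$, expand
\[\log(1-w/a_j)=\log w-2\pi it_j+\log(1-a_j/w).\]
This gives $\tau=\rho(t)+\frac i{2\pi}N\log w+vw+o(1)$, modulo $L$. So Definition \ref{def:LG} holds.

Finally, let $g_j$ be the genus of $C_j$. The singular fibres are four nodal surfaces and, for each $j$, a Type III surface with $g_j+1$ components and Euler number $22+2g_j$. Hence
\[e(Y_t,F)=-4+\sum(2g_j-2)=-e(X),\qquad b_2(Y_t,F)=\sum g_j=h^{2,1}(X).\]
By the local invariant cycle theorem, the image of $H^2(Y_t;\bQ)$ in $H^2(F;\bQ)$ is the space of monodromy invariants. The invariants of $G$ form $T_0^\perp$, and those of the monodromy at $a_j$ form $\{\epsilon,C_j\}^\perp$. Their intersection is the space required by Definition \ref{def:top}.
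\end{proof}

\subsection{Mirror symmetry}

We can now prove Theorem \ref{thm:intro2}. For a threefold $W_t$ obtained by gluing, let $\Omega_t$ be the holomorphic $3$-form with period $1$ on the cycle swept out by $\epsilon$ over $|w|=1$.

\begin{theorem}\label{thm:mirror}
Under the hypotheses of Theorem \ref{thm:intro2}, the union $X_0=X_1\cup_ZX_2$ of the two blow-ups is the central fibre of a Tyurin degeneration of Calabi-Yau threefolds $V$. There is a nonempty open cone $U$ of ample classes on $X_0$ to which Theorem \ref{thm:glue} applies. The resulting Calabi-Yau threefolds $W_t$ are fibred by $\check L$-polarized K3 surfaces, and
\[h^{1,1}(W_t)=h^{2,1}(V),\qquad h^{2,1}(W_t)=h^{1,1}(V)=m+1-\operatorname{rank}L.\]
For $\omega\in U$ and $\Imm t=y\omega$, we have
\[\Big|\int_{W_t}\Omega_t\wedge\overline\Omega_t\Big|\sim\frac43\,y^3\int_V\omega^3\qquad(y\to\infty).\]
\end{theorem}

\begin{proof}
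By \eqref{eq:balance}, for $0\leq x\leq1$ we have
\[\gamma(x):=xN_1'-\sum(x-x_j)_+C_j=(1-x)N_2'-\sum(x_j-x)_+C_j.\]
This path is concave with respect to the nef cone of $Z$. It vanishes at both ends and is ample at $x_1$, so it is ample for $0<x<1$. Put $x_0=0$ and $x_{m+1}=1$, choose $x\in(x_q,x_{q+1})$, and set
\[\omega_1=-xK_{X_1'}-\sum_{j\leq q}(x-x_j)E_j,\qquad\omega_2=-(1-x)K_{X_2'}-\sum_{j>q}(x_j-x)E_j.\]
Both classes restrict to $\gamma(x)$.

Each $\omega_i$ is built in stages. At each stage we pull back a nef class and add a positive multiple of the strict transform of $Z$, and the sum is ample on $Z$. So $\omega_i$ is nef. The same is true of all nearby classes on $X_i$, so $\omega_i$ is ample. Thus $X_0$ is projective. Since $N_1+N_2=0$, it is smoothable by Kawamata and Namikawa \cite[Theorem 4.2]{KN}.

The classes $\omega_i$ satisfy the hypotheses of Proposition \ref{prop:exist}, so Theorem \ref{thm:glue} applies and exchanges the Hodge numbers. Lee's formula \cite{Lee1} gives $h^{1,1}(V)=b_2(X_1)+b_2(X_2)-\operatorname{rank}L-1$, which is the stated value.

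It remains to compute the integral. On $A$, the function $g_-$ of each half tends to $1$. So on each half, $\Omega_t$ is $\pm(1+o(1))$ times the form constructed in Proposition \ref{prop:exist}. The gluing changes the parameters only by holomorphic functions of size $o(1)$. Hence \eqref{eq:trop} still holds, with the points $a_j$ slightly moved.

The core contributes $O(1)$ to the integral. Outside the core we have $\int_F\sigma\wedge\overline\sigma=2(\Imm\tau)^2$ and $g_-=1+O(1/u)$, and the $\lambda_j$ are uniformly square integrable against $|dw/w|^2$. So the $i$th half contributes
\[(4+o(1))\int_0^{y_0}\Gamma(\xi)^2\,d\xi.\]
Let $\omega(\xi)=-(y_0-\xi)K_{X_i'}-\sum(y_j-\xi)_+E_j$. This class is pulled back from an intermediate blow-up, on which its derivative is minus the class of $Z$. Therefore $\frac{d}{d\xi}\omega(\xi)^3=-3\Gamma(\xi)^2$, and $\int_0^{y_0}\Gamma^2\,d\xi=\frac13(\Imm t_i)^3$. Adding the two halves gives the result, because $\int_V\omega^3=\omega_1^3+\omega_2^3$.
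\end{proof}

The last formula is the asymptotic form of the Weil-Petersson potential that mirror symmetry predicts at the large complex structure limit of $W$.

\begin{example}\label{ex:main}
For $6\leq d\leq10$, let $Z$ be a K3 surface whose Picard lattice has a basis $D_1,D_2$ with $D_i^2=4$ and $D_1\cdot D_2=d$. Put
\[C_1=5D_1-D_2,\qquad C_2=5D_2-D_1.\]
The lattice has no nonzero isotropic vectors, and it has no roots unless $d=7$. For $d=7$ we choose the chamber bounded by the roots $3D_1-D_2$ and $3D_2-D_1$. In every case the four classes $D_i$ and $C_i$ are ample. By \cite{SD}, each $D_i$ embeds $Z$ as a quartic in $\bP^3$, and each $C_i$ is the class of a smooth curve of genus $53-5d$.

Condition \eqref{eq:balance} holds with $(x_1,x_2)=(\frac16,\frac56)$. The lattice $L=\Pic(Z)$ has rank two and is not unimodular, and $L^\perp$ contains $H$ by \cite[Corollary 1.13.5]{Nik}. So Theorem \ref{thm:mirror} applies to $\mathrm{Bl}_{C_1}\bP^3\cup_Z\mathrm{Bl}_{C_2}\bP^3$.

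The smoothing $V$ has Picard number one. The hyperplane class on the first component, together with five times the hyperplane class minus $E_2$ on the second, gives an ample class on $V$ of degree $d+10$. The mirror $W$ has one complex modulus. It is fibred by K3 surfaces of generic Picard rank $18$, with eight nodal fibres and two Type III fibres. The invariants are as follows.
\[
\begin{array}{|c|c|c|c|}
\hline
d&\text{Degree of }V&h^{2,1}(V)=h^{1,1}(W)&\text{Components of each Type III fibre}\\
\hline
6&16&65&24\\
7&17&55&19\\
8&18&45&14\\
9&19&35&9\\
10&20&25&4\\
\hline
\end{array}
\]
The first row has the invariants of an intersection of four quadrics in $\bP^7$. The next two have those of threefolds 4 and 8 in \cite[Table 1]{CGKK}. The last two do not appear in that table.
\end{example}

\begin{thebibliography}{CGKK}

\bibitem[AE1]{AE} V. Alexeev and P. Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. \textbf{198} (2023).

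\bibitem[AE2]{AE2} V. Alexeev and P. Engel, \emph{On lattice-polarized K3 surfaces}, arXiv:2505.22557.

\bibitem[Aur]{Aur} D. Auroux, \emph{Special Lagrangian fibrations, mirror symmetry and Calabi-Yau double covers}, Ast\'erisque \textbf{321} (2008).

\bibitem[BD]{BD} L. J. Barrott and C. F. Doran, \emph{Towards the Doran-Harder-Thompson conjecture via the Gross-Siebert program}, arXiv:2105.02617.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[CGKK]{CGKK} S. Coughlan, \L. Go\l\k{e}biowski, G. Kapustka, and M. Kapustka, \emph{Arithmetically Gorenstein Calabi-Yau threefolds in $\bP^7$}, arXiv:1609.01195.

\bibitem[Dol]{Dol} I. V. Dolgachev, \emph{Mirror symmetry for lattice polarized K3 surfaces}, J. Math. Sci. \textbf{81} (1996).

\bibitem[DHNT]{DHNT} C. F. Doran, A. Harder, A. Y. Novoseltsev, and A. Thompson, \emph{Calabi-Yau threefolds fibred by high rank lattice polarized K3 surfaces}, arXiv:1701.03279.

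\bibitem[DHT]{DHT} C. F. Doran, A. Harder, and A. Thompson, \emph{Mirror symmetry, Tyurin degenerations and fibrations on Calabi-Yau manifolds}, String-Math 2015, Proc. Sympos. Pure Math. \textbf{96} (2017).

\bibitem[DJPT]{DJPT} C. F. Doran, J. M. Jones, E. Pichon-Pharabod, and A. Thompson, \emph{Computational tools for families of elliptic surfaces: N\'eron-Severi and mirror symmetry}, arXiv:2611.41585.

\bibitem[DKY]{DKY} C. F. Doran, J. Kostiuk, and F. You, \emph{The Doran-Harder-Thompson conjecture for toric complete intersections}, arXiv:1910.11955.

\bibitem[DPS]{DPS} C. F. Doran, B. Pioline, and T. Schimannek, \emph{Enumerative geometry and modularity in two-modulus K3-fibered Calabi-Yau threefolds}, arXiv:2408.02994.

\bibitem[For]{For} F. Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[FS]{FS} R. Friedman and F. Scattone, \emph{Type III degenerations of K3 surfaces}, Invent. Math. \textbf{83} (1986).

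\bibitem[Fuj]{Fuj} O. Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem[GT]{GT} L. Giovenzana and A. Thompson, \emph{Degenerations and fibrations of K3 surfaces: lattice polarisations and mirror symmetry}, arXiv:2405.12009.

\bibitem[Gol]{Gol} V. Golyshev, \emph{Classification problems and mirror duality}, London Math. Soc. Lecture Note Ser. \textbf{338} (2007).

\bibitem[HT]{HT} B. Hassett and Y. Tschinkel, \emph{Rational points on K3 surfaces and derived equivalence}, arXiv:1411.6259.

\bibitem[HL]{HL} K. Hulek and C. Liese, \emph{The Mori fan of the Dolgachev-Nikulin-Voisin family in genus $2$}, arXiv:1911.06862.

\bibitem[Kan]{Kan} A. Kanazawa, \emph{Doran-Harder-Thompson conjecture via SYZ mirror symmetry: elliptic curves}, arXiv:1612.04623.

\bibitem[KN]{KN} Y. Kawamata and Y. Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi-Yau varieties}, Invent. Math. \textbf{118} (1994).

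\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Brill-Noether-Petri without degenerations}, J. Differential Geom. \textbf{23} (1986).

\bibitem[Lee1]{Lee1} N.-H. Lee, \emph{Calabi-Yau construction by smoothing normal crossing varieties}, arXiv:math/0604596.

\bibitem[Lee2]{Lee2} N.-H. Lee, \emph{Mirror pairs of Calabi-Yau threefolds from mirror pairs of quasi-Fano threefolds}, J. Math. Pures Appl. \textbf{141} (2020).

\bibitem[Nik]{Nik} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. \textbf{14} (1980).

\bibitem[PS]{PS} M. Popa and C. Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma \textbf{1} (2013).

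\bibitem[SD]{SD} B. Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. \textbf{96} (1974).

\bibitem[Sai]{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Extending polarizations on families of K3 surfaces}, The birational geometry of degenerations, Progr. Math. \textbf{29} (1983).

\end{thebibliography}

\end{document}
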